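\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{On the Borho--Dixmier problem and primitive ideals in families}
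\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the primitive spectrum of the enveloping algebra of any finite dimensional complex Lie algebra is a countable disjoint union of subspaces homeomorphic to smooth affine varieties. This solves a problem of Borho and Dixmier, whose solution was known for semisimple and for solvable Lie algebras.

The partition extends to the prime spectrum, and a set of prime ideals meets only finitely many of its parts exactly when the Goldie rank is bounded on it. In particular, the completely prime primitive ideals lie in finitely many algebraic families.
\end{abstract}

\section*{Introduction}

The purpose of this paper is to parametrize the primitive ideals of an arbitrary enveloping algebra by algebraic varieties. Let $\g$ be a finite dimensional complex Lie algebra, let $U=U(\g)$, and give the sets $\Prim U\subset\Spec U$ of primitive and prime ideals the Jacobson topology. In the early 1970s, Borho and Dixmier asked whether $\Prim U$ is a countable union of algebraic varieties; see \cite[\S 4]{Pr10}, where Premet records the problem and solves it for semisimple $\g$. One wants the varieties to be tied to the ideals they parametrize, so we begin by saying precisely what we require of them.

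If $P\in\Spec U$, then the Goldie quotient ring $Q(P)$ of $U/P$ is a matrix ring $M_r(D)$ over a division ring. The integer $r=\rk P$ is the \textit{Goldie rank} of $P$, and the center $C(P)$ of $Q(P)$ is the \textit{heart} of $P$. Put
\[\widehat{P}=\ker\bigl(C(P)\otimes U\to Q(P)\bigr).\]
A \textit{chart} is a pair $(T,\mc I)$ where:
\begin{itemize}
\item $T=\Spec R$ for a finitely generated commutative $\C$-algebra $R$ which is a domain,
\item $\mc I$ is an ideal of $R\otimes U$,
\end{itemize}
subject to the conditions below. In them, $t$ is any point of the scheme $T$, $\kappa(t)$ is its residue field, $\mc I_t$ is the ideal of $\kappa(t)\otimes U$ generated by $\mc I$, and $P_t=\mc I_t\cap U$.
\begin{enumerate}[label=(\roman*)]
\item The associated graded of $(R\otimes U)/\mc I$ for the standard filtration is a projective $R$-module.
\item Each $P_t$ is prime, and there is a $\C$-isomorphism $\kappa(t)\cong C(P_t)$ which carries $\mc I_t$ onto $\widehat{P_t}$.
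\item The map $t\mapsto P_t$ is a homeomorphism from $T$ onto a subspace of $\Spec U$, called the \textit{image} of the chart.
\end{enumerate}
By the Dixmier--Moeglin equivalence \cite{Mo,IS}, a prime ideal is primitive if and only if its heart is $\C$. So $P_t$ is primitive exactly when $t$ is a closed point.

Our main result is the following (see Theorem \ref{thmmain}).

\begin{introthm}
\label{ithmmain}
Let $\g$ be any finite dimensional complex Lie algebra. Then $\Spec U$ is the disjoint union of the images of countably many charts $(T_i,\mc I_i)$ with $T_i$ smooth. In particular, $\Prim U$ is a countable disjoint union of subspaces homeomorphic to smooth irreducible affine varieties. The charts can be chosen so that a subset of $\Spec U$ meets only finitely many of their images if and only if the Goldie rank is bounded on it.
\end{introthm}

The proof goes through modules. For an integer $d\geq 1$, we call a module \textit{$d$-elementary} if it is built from a simple module of dimension at most $d$ over a finite $W$-algebra by the operations of Mackey theory: inflation, induction from the stabilizer of a character of an abelian ideal, and tensor product with an oscillator module (Definition \ref{defelem}). These modules are simple for \textit{all} values of the parameters, and they are the fibers of one family of finite type. The main point is then the following theorem, which is Theorem \ref{thmrealize}.

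\begin{introthm}
\label{ithmrealize}
For every $n$ there is an integer $c(n)$ with the following property. Let $\g$ be a Lie algebra of dimension at most $n$ over a field $k\supset\C$, and let $P$ be a prime ideal of $U(\g)$ of Goldie rank $r$. Then for some algebraically closed field $\Omega\supset k$, the ideal $P$ is the annihilator in $U(\g)$ of a $c(n)r$-elementary $\g_\Omega$-module.
\end{introthm}

We need general fields here even to treat complex primitive ideals. Given an abelian ideal $\mf a$ of $\g$, we use the generic character of $\mf a$ allowed by $P$, rather than a complex one. Its stabilizer is a Lie algebra over a function field, and the relevant quotient of its enveloping algebra is a subring of $Q(P)$. Hence the Goldie rank never increases in the induction, and it does not matter whether $\g$ is algebraic. We end with a semisimple Lie algebra over an uncontrolled field. After an extension of bounded degree, translation functors bound the dimension of the $W$-algebra module in terms of the Goldie rank.

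To deduce Theorem \ref{ithmmain}, we show that annihilators generically commute with specialization (Proposition \ref{propann}). We then show that the parameters on which an annihilator depends lie in its heart (Lemma \ref{lemheart}). This lets us cut out any closed set of parameters by an ideal of $U$, which gives condition (iii).

One consequence is the following (see Corollary \ref{corbounded}).

\begin{introthm}
\label{ithmbounded}
Fix $\g$ and $r\geq1$. The primitive ideals of $U$ of Goldie rank at most $r$ are generated in bounded degree, and the quotients of $U$ by them have only finitely many Hilbert functions.
\end{introthm}

Let us now compare these results with earlier work. The closest is Premet's theorem \cite[Theorem 4.3]{Pr10} that, for semisimple $\g$, the set $\Prim U$ is a countable disjoint union of quasi-affine varieties. We take from it the use of varieties of simple $W$-algebra modules. Also for semisimple $\g$, Borho and Joseph \cite{BJ} studied the families of primitive ideals of given Goldie rank, and their topology, by means of parabolic induction and Goldie rank polynomials. For solvable $\g$, a finite partition of $\Prim U$ into varieties follows from the bicontinuity of the Dixmier map \cite{Ma} and Rosenlicht's theorem on quotients. For algebraic $\g$, the primitive ideals were classified by Duflo \cite{Du82} and Moeglin--Rentschler \cite{MoR} in terms of linear forms and ideals for their stabilizers. To our knowledge, neither the partition into varieties nor the finiteness for bounded Goldie rank was known for general $\g$.

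Several of our tools are classical. The reduction through abelian and Heisenberg ideals is that of Dixmier and Duflo \cite{Dix,Du82}. Stabilizers over function fields are used in a similar way, for Poisson algebras, by Sadetov \cite{Sa}. The behavior of multiplicity and Goldie rank under translation goes back to Joseph \cite{Jo}; we give a proof because we need it over fields which are not algebraically closed.

There are seven sections. Section \ref{secback} collects background, and Section \ref{secann} treats annihilators in families. Section \ref{secmult} proves the bound we need in the semisimple case, and Section \ref{secelem} proves Theorem \ref{ithmrealize}. Charts are constructed in Section \ref{secheart}, and Theorems \ref{ithmmain} and \ref{ithmbounded} are proved in Section \ref{secpart}. Section \ref{secrem} contains examples and remarks.

\subsection*{Notation and conventions}
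All fields contain $\C$, and $\Omega$ always denotes an algebraically closed field. Lie algebras are finite dimensional. Ideals are two-sided and modules are left modules unless we say otherwise. Extension of scalars is denoted by a subscript, as in $\g_K$ or $U_R$. The standard filtration of an enveloping algebra is written $F_jU$.

If $X\ne0$ is a $U(\g)$-module generated by a finite dimensional subspace $X_0$, then $\dim (F_jU)X_0\sim m(X)j^s/s!$, where $s$ is the Gelfand--Kirillov dimension of $X$. The positive integer $m(X)$ is the \textit{multiplicity} of $X$. The \textit{Hilbert function} of $U/I$ is $j\mapsto\dim F_jU/(I\cap F_jU)$.

\section{Background on Goldie rank and on semisimple Lie algebras}
\label{secback}

We use freely the theory of prime noetherian rings in \cite[Chapters 2 and 3]{MR}. Our first lemma is a simple form of the additivity principle of Joseph--Small and Warfield \cite{JS,Wa}.

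\begin{lemma}
\label{lemsubring}
Let $B$ be a noetherian subring of $Q=M_r(D)$, with $D$ a division ring. Then there are prime ideals $J_1,\dotsc,J_s$ of $B$, each of Goldie rank at most $r$, such that $J_1\dotsb J_s=0$. In particular, if $B$ is prime then its Goldie rank is at most $r$.
\end{lemma}

\begin{proof}
Take a composition series $0=Q_0\subset\dotsb\subset Q_s=Q$ of $(B,Q)$-bimodules, and let $J_i$ be the annihilator in $B$ of $Q_i/Q_{i-1}$. The $J_i$ are prime because these bimodules are simple, and $J_1\dotsb J_s=0$. Now $B/J_i$ embeds in $\End_Q(Q_i/Q_{i-1})\cong M_{r_i}(D)$ with $r_i\leq r$. By the Faith--Utumi theorem, a prime noetherian ring of Goldie rank $r'$ contains a nilpotent element of index exactly $r'$. Hence $\rk J_i\leq r$.
\end{proof}

\begin{lemma}
\label{lemmult}
Let $\g$ be a Lie algebra over a field, let $P\subset U(\g)$ be prime of Goldie rank $r$, and put $A=U(\g)/P$. Let $X\neq0$ be a finitely generated torsion-free $A$-module, and let $p$ be the length of $Q(P)\otimes_AX$. Then $r\,m(X)=p\,m(A)$. In particular, $r\leq m(A)$.
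\end{lemma}

\begin{proof}
The modules $X^r$ and $A^p$ both localize to $Q(P)^p$. Clearing denominators on the right embeds $X^r$ in $A^p$, and clearing them on the left embeds $A^p$ in $X^r$. So they have the same multiplicity. For the last assertion, let $X$ be a uniform left ideal.
\end{proof}

We will often use \textit{generic freeness} in the following form. Let $R$ be a finitely generated commutative $\C$-algebra which is a domain, let $\mf k$ be a Lie algebra which is free of finite rank over $R$, and let $\mc M$ be a finitely generated $U(\mf k)$-module, filtered by means of a finite generating set. Then after inverting a nonzero element of $R$, both $\gr\mc M$ and $\mc M$ are free over $R$. This is Grothendieck's lemma applied to $\gr\mc M$; compare \cite[2.6.3]{Dix}. By noetherian induction, it follows that for any $v\in\mc M$, the set of points of $\Spec R$ at which $v$ vanishes in the fiber is constructible.

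Now let $\mf s$ be a complex semisimple Lie algebra. For each of the finitely many nilpotent orbits, choose a representative $e$. Attached to $e$ are a cyclic $U(\mf s)$-module $Y_e$, the generalized Gelfand--Graev module, and the finite $W$-algebra $\mc W_e=\End_{\mf s}(Y_e)^{\mathrm{op}}$, which is a finitely generated $\C$-algebra \cite{Pr02}. Their formation commutes with field extension.

\begin{theorem}[Skryabin, Losev]
\label{thmW}
\begin{enumerate}[label=(\alph*)]
\item If $V$ is a simple $(\mc W_e)_\Omega$-module, then $Y_e\otimes_{\mc W_e}V$ is a simple $\mf s_\Omega$-module.
\item Every primitive ideal $I$ of $U(\mf s_\Omega)$ is the annihilator of such a module, for some $e$ and some $V$ with $(\dim_\Omega V)^2\leq m(U(\mf s_\Omega)/I)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Skryabin's equivalence, proved in the appendix to \cite{Pr02}. For (b), take $e$ in the dense orbit of the associated variety of $I$. By \cite[Theorem 1.2.2]{Lo}, there is an ideal $I_\dagger$ of $(\mc W_e)_\Omega$ whose codimension is the multiplicity of $\gr(U(\mf s_\Omega)/I)$ along that orbit, and we may take for $V$ any simple module killed by $I_\dagger$. The multiplicity along the orbit is at most $m(U(\mf s_\Omega)/I)$.
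\end{proof}

Fix a Borel subalgebra of $\mf s$ and a Cartan subalgebra $\mf t$ in it, with roots $\Phi$, Weyl group $W$ and half sum of positive roots $\rho$. For a field $k$ and $\lambda\in\mf t_k^*$, let $L_k(\lambda)$ be the simple $\mf s_k$-module of highest weight $\lambda$, and let $\chi_\lambda$ be its central character. We have $K\otimes_kL_k(\lambda)=L_K(\lambda)$ for any extension $K/k$. Put
\[\Phi_\lambda=\{\alpha\in\Phi\mid\langle\lambda+\rho,\alpha^\vee\rangle\in\Z\}.\]

\begin{theorem}[Duflo, Bernstein--Gelfand, Jantzen]
\label{thmtransl}
Let $\lambda\in\mf t_\Omega^*$.
\begin{enumerate}[label=(\alph*)]
\item Every prime ideal of $U(\mf s_\Omega)$ containing $\ker\chi_\lambda$ is the annihilator of $L_\Omega(w(\lambda+\rho)-\rho)$ for some $w\in W$.
\item Suppose $\lambda-\lambda_0$ is an integral weight, and that for every $\alpha\in\Phi_\lambda$ the integers $\langle\lambda+\rho,\alpha^\vee\rangle$ and $\langle\lambda_0+\rho,\alpha^\vee\rangle$ have the same sign (positive, negative or zero). Let $E$ be the finite dimensional simple module with extremal weight $\lambda-\lambda_0$, and let $\Theta(M)$ be the generalized $\chi_\lambda$-eigenspace of $E\otimes M$. Then $\Theta$ is an equivalence between the categories of modules with generalized central characters $\chi_{\lambda_0}$ and $\chi_\lambda$. Its inverse is the analogous functor defined by $E^*$, and it takes $L_\Omega(\lambda_0)$ to $L_\Omega(\lambda)$.
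\end{enumerate}
\end{theorem}

\begin{proof}
For primitive ideals, (a) is the main theorem of \cite{Du77}. A prime ideal is the intersection of the primitive ideals above it; here these are finite in number, so it is one of them. For (b), see \cite[Theorem 4.1]{BG} and \cite[Theorem 2.11]{Ja}.
\end{proof}

\section{Annihilators in families}
\label{secann}

In this section $\g$ is a complex Lie algebra, $U=U(\g)$, and $R$ is a finitely generated commutative $\C$-algebra. The proof of the next proposition uses a device of Hochster and Roberts \cite[\S 8]{HR}.

\begin{proposition}
\label{propann}
Assume $R$ is a domain, and let $\mc M$ be a finitely generated $U_R$-module. After inverting a nonzero element of $R$, there is an ideal $\mc I\subset U_R$ with $\gr(U_R/\mc I)$ free over $R$, such that for every field $K$ and every $\C$-algebra map $R\to K$ we have
\[\Ann_{U_K}(K\otimes_R\mc M)=K\otimes_R\mc I.\]
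\end{proposition}

\begin{proof}
We first reduce to the cyclic case. Let $v_1,\dotsc,v_p$ generate $\mc M$, and let $\mc M'\subset\mc M^p$ be generated by $v=(v_1,\dotsc,v_p)$. By generic freeness we may assume $\mc M^p/\mc M'$ is free over $R$. Then each fiber of $\mc M'$ embeds in that of $\mc M^p$, and so has the same annihilator as the fiber of $\mc M$. Thus we may assume $\mc M=U_Rv$.

Let $G\subset GL(\g)$ be the Zariski closure of the group generated by the automorphisms $\exp(\ad x)$, $x\in\g$. It acts rationally on each $F_jU$, and a subspace of $U_K$ is stable under $G$ if and only if it is stable under $\ad\g$. The annihilator of $K\otimes_R\mc M$ is the largest ideal which kills $v$, so it equals
\begin{equation}
\label{eqnann}
\{u\in U_K\mid g(u)v=0\textrm{ for all }g\in G\}.
\end{equation}
Let $\sigma:U_R\to\C[G]\otimes U_R$ be the coaction, which is a homomorphism of algebras. Put $N=\C[G]\otimes\mc M$ and define
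\[\Psi:U_R\to N,\qquad\Psi(u)=\sigma(u)(1\otimes v).\]
Then \eqref{eqnann} is the kernel of $K\otimes_R\Psi$. Let $\mc I=\ker\Psi$. This is a $G$-stable left ideal, hence an ideal.

Choose generators $x_1,\dotsc,x_s$ of $\C[G]$. Letting $U_R$ act through $\sigma$ makes $N$ a module over the polynomial ring $U_R[x_1,\dotsc,x_s]$. It is generated by $1\otimes v$, because $\C[G]\sigma(U_R)=\C[G]\otimes U_R$. Let $N_{-1}=0$, let $N_0$ be the image of $\Psi$, and let $N_j=\sum_{|\nu|\leq j}x^\nu N_0$. Then $\bigoplus_{j\geq0}N_j/N_{j-1}$ is again a cyclic $U_R[x_1,\dotsc,x_s]$-module. Since this ring is an enveloping algebra over $R$, we may assume the sum is free over $R$. Then every $N_j/N_{j-1}$ is projective, and so $N_0$ and $N/N_0$ are projective. Therefore the kernel of $\Psi$ commutes with every base change. A last application of generic freeness makes $\gr(U_R/\mc I)$ free.
\end{proof}

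\begin{corollary}
\label{corhilb}
Let $\mc M$ be a finitely generated $U_R$-module. As $R\to K$ runs over all $\C$-algebra maps to fields, the algebras $U_K/\Ann(K\otimes_R\mc M)$ have only finitely many Hilbert functions.
\end{corollary}

\begin{proof}
When $R$ is a domain and $\gr(U_R/\mc I)$ is projective, all fibers of $U_R/\mc I$ have the same Hilbert function. Now use the proposition and noetherian induction.
\end{proof}

\section{A theorem on multiplicities of primitive quotients}
\label{secmult}

We keep the notation of Section \ref{secback} for the complex semisimple Lie algebra $\mf s$. In the following theorem, the Goldie rank is computed over $k$ and not over its algebraic closure.

\begin{theorem}
\label{thmmult}
There is a constant $b(\mf s)$ such that for every field $k$ and every $\lambda\in\mf t_k^*$, the ideal $I=\Ann L_k(\lambda)$ satisfies
\[m(U(\mf s_k)/I)\leq b(\mf s)(\rk I)^2.\]
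\end{theorem}

\begin{proof}
In Step 1 we move $\lambda$ to a weight for which the multiplicity is bounded, and in Step 2 we compare the two weights. ``Bounded'' will mean bounded in terms of $\mf s$ alone.

\textit{Step 1.} Choose a base $\beta_1,\dotsc,\beta_s$ of the root system $\Phi_\lambda$ with $\langle\lambda+\rho,\beta_i^\vee\rangle\geq0$ for all $i$. Since $\Phi$ has finitely many subsets, there are a bounded integer $N\geq1$ and integral weights $\nu_i$ with $\langle\nu_i,\beta_j^\vee\rangle=N\delta_{ij}$. Subtract multiples of the $\nu_i$ from $\lambda$ so that each positive $\langle\lambda+\rho,\beta_i^\vee\rangle$ moves into $[1,N]$ and the others stay zero. The resulting weight $\lambda_0$ satisfies the hypothesis of Theorem \ref{thmtransl}(b), and the integers $\langle\lambda_0+\rho,\alpha^\vee\rangle$, $\alpha\in\Phi_\lambda$, are bounded.

The composition factors of the Verma module of highest weight $\lambda_0$ have highest weights $w(\lambda_0+\rho)-\rho$ with $w$ in the Weyl group of $\Phi_\lambda$. Its maximal submodule is generated by vectors of these weights, and they differ from $\lambda_0$ by bounded elements of the root lattice. Hence $L_k(\lambda_0)$ is the quotient of $U(\mf s_k)$ by a left ideal generated in bounded degree. All such quotients are fibers of one finitely generated $U(\mf s)_R$-module, with $R$ the polynomial ring in the coefficients of the generators. So by Corollary \ref{corhilb}, the algebra $A_0=U(\mf s_k)/\Ann L_k(\lambda_0)$ satisfies $m(A_0)\leq b(\mf s)$ for a suitable constant.

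\textit{Step 2.} Put $A=U(\mf s_k)/I$, and let $r$ and $r_0$ be the Goldie ranks of $A$ and $A_0$. The functor $\Theta$ is defined over $k$. Let $X=\Theta(A_0)$, a direct summand of the bimodule $E\otimes A_0$. We claim that $X$ is a finitely generated projective generator for $A$, and that right multiplication identifies $A_0$ with $\End_A(X)^{\mathrm{op}}$.

These assertions can be checked after a field extension, so for the claim we may take $k$ algebraically closed. The $A_0$-modules are exactly the subquotients of direct products of copies of $L_k(\lambda_0)$, and similarly for $A$. The functor $\Theta$ and its inverse are exact and commute with such products. By Theorem \ref{thmtransl}(b), they therefore restrict to inverse equivalences between $A_0$-modules and $A$-modules. The claim follows by Morita theory.

The Goldie quotient ring of $A_0$ is thus the opposite of the endomorphism ring of $Q(I)\otimes_AX$, so this module has length $r_0$. Lemma \ref{lemmult} gives $r\,m(X)=r_0\,m(A)$. The same argument on the right gives $r_0\,m'(X)=r\,m(A_0)$, where $m'$ denotes multiplicity as a right module. The adjoint action of $\mf s_k$ on $E\otimes A_0$ is locally finite, so $X$ has an $\ad$-stable finite dimensional generating subspace $X_0$. Then $(F_jU)X_0=X_0(F_jU)$, whence $m(X)=m'(X)$. We conclude that
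\[m(A)=(r/r_0)^2m(A_0)\leq b(\mf s)r^2.\qedhere\]
\end{proof}

\begin{corollary}
\label{corss}
There is a nondecreasing sequence of positive integers $c(n)$ with the following property. Let $\mf s'$ be a semisimple Lie algebra of dimension at most $n$ over a field $k$, and let $P\subset U(\mf s')$ be prime with heart $k$ and Goldie rank $r$. Let $\Omega$ be an algebraic closure of $k$. Then there are a complex semisimple $\mf s$ and an isomorphism $\mf s'_\Omega\cong\mf s_\Omega$ such that $P$ is the annihilator in $U(\mf s')$ of some $Y_e\otimes_{\mc W_e}V$, with $V$ simple and $\dim_\Omega V\leq c(n)r$.
\end{corollary}

\begin{proof}
The Galois group of $k$ permutes the roots of a Cartan subalgebra of $\mf s'$, so $\mf s'$ splits over an extension of degree at most $n!$. The center of $U(\mf s')$ acts on $A=U(\mf s')/P$ by a $k$-valued character, which corresponds to a Galois stable set of at most $|W|\leq n!$ weights. So over an extension $k'\subset\Omega$ of degree $\delta\leq(n!)^2$, we have $\mf s'_{k'}\cong\mf s_{k'}$, and the character is $\chi_\lambda$ with $\lambda\in\mf t_{k'}^*$.

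Apply Lemma \ref{lemsubring} to the subring $k'\otimes_kA$ of $M_\delta(Q(P))$. Since $A$ is prime, one of the resulting ideals meets $A$ in zero. This gives a prime $P'\subset U(\mf s_{k'})$ lying over $P$ with $\rk P'\leq\delta r$. Likewise, since $P'_\Omega$ contains a product of primes minimal over it, one of these, say $P''$, lies over $P'$. By Theorem \ref{thmtransl}(a), after changing $\lambda$ we have $P''=\Ann L_\Omega(\lambda)$. Hence $P'=\Ann L_{k'}(\lambda)$ and $P''=P'_\Omega$. Theorem \ref{thmmult} gives $m(U(\mf s_\Omega)/P'')\leq b(\mf s)\delta^2r^2$. Now apply Theorem \ref{thmW}(b), and note that there are only finitely many $\mf s$ of dimension at most $n$.
\end{proof}

\section{Application to arbitrary Lie algebras}
\label{secelem}

We begin with two standard constructions for a Lie algebra $\g$ over a field $k$. If $\mf h\subset\g$ is a subalgebra and $N$ an $\mf h$-module, write $\Ind N=U(\g)\otimes_{U(\mf h)}N$. By the Poincar\'e--Birkhoff--Witt theorem,
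\begin{equation}
\label{eqnindann}
\Ann(\Ind N)\textrm{ is the largest ideal of }U(\g)\textrm{ contained in }U(\g)\Ann(N).
\end{equation}
If $\mf a$ is an abelian ideal of $\g$ and $f\in\mf a^*$, put $\g^f=\{x\in\g\mid f([x,\mf a])=0\}$. The following is a case of Blattner's criterion \cite{Bl}.

\begin{lemma}
\label{lemblattner}
Let $N$ be a $\g^f$-module on which $\mf a$ acts by $f$. Then every nonzero submodule of $\Ind N$ meets $1\otimes N$ nontrivially. In particular, if $N$ is simple then so is $\Ind N$.
\end{lemma}

\begin{proof}
Let $x_1,\dotsc,x_s$ be a basis of a complement to $\g^f$, and choose $a_j\in\mf a$ with $f([a_j,x_i])=\delta_{ij}$. The filtration of $\Ind N$ by the subspaces $(F_pU)(1\otimes N)$ has associated graded $k[x_1,\dotsc,x_s]\otimes N$. By induction on $p$, for $a\in\mf a$ the operator $a-f(a)$ lowers the filtration by one and induces $\sum_if([a,x_i])\partial/\partial x_i$. So $a_j-f(a_j)$ induces $\partial/\partial x_j$. Given a nonzero vector, a suitable product of these operators therefore takes it to a nonzero vector in $1\otimes N$.
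\end{proof}

By a \textit{Heisenberg decomposition} we mean a decomposition $\g=\mf l\oplus\mf v$, together with a nonzero element $z\in\mf l$ central in $\g$, such that $\mf l$ is a subalgebra, $\mf v\ne0$, $[\mf l,\mf v]\subset\mf v$, and $[v,v']=\omega(v,v')z$ for a symplectic form $\omega$ on $\mf v$. Let $\mc A(\mf v)$ be the Weyl algebra of $(\mf v,\omega)$. The adjoint action maps $\mf l$ to $\mf{sp}(\mf v)$, which embeds in $\mc A(\mf v)$ as the symmetrized quadratic elements. This gives a Lie homomorphism $\theta:\mf l\to\mc A(\mf v)$ with $[\theta(x),v]=[x,v]$. The formulas $v\mapsto v\otimes1$ and $x\mapsto\theta(x)\otimes1+1\otimes x$ define an isomorphism
\begin{equation}
\label{eqnheis}
U(\g)/(z-1)\cong\mc A(\mf v)\otimes_k U(\mf l)/(z-1),
\end{equation}
whose inverse sends $1\otimes x$ to $x-\theta(x)$. We write $\mc F$ for the polynomial representation of $\mc A(\mf v)$ attached to a symplectic basis of $\mf v$. It is absolutely simple.

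\begin{definition}
\label{defelem}
Let $d\geq1$. We define the \textit{$d$-elementary} modules of a Lie algebra $\g$ over $\Omega$ by induction on $\dim\g$. They are the modules isomorphic to one of the following.
\begin{enumerate}[label=(\alph*)]
\item $Y_e\otimes_{\mc W_e}V$, where $\g\cong\mf z\oplus\mf s_\Omega$ with $\mf z$ abelian and acting by a character, $\mf s$ is complex semisimple, and $V$ is simple of dimension at most $d$. We allow $\mf s=0$, in which case the module is one dimensional.
\item A $d$-elementary module of a quotient of $\g$ by a nonzero ideal.
\item $\Ind N$, where $\mf a$ is an abelian ideal, $f\in\mf a^*$, $\g^f\neq\g$, and $N$ is a $d$-elementary $\g^f$-module on which $\mf a$ acts by $f$.
\item $\mc F\otimes N$, with the action given by \eqref{eqnheis}, where $\g=\mf l\oplus\mf v$ is a Heisenberg decomposition and $N$ is a $d$-elementary $\mf l$-module on which $z$ acts by $1$.
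\end{enumerate}
\end{definition}

These modules are simple, by Theorem \ref{thmW}(a), Lemma \ref{lemblattner} and \eqref{eqnheis}.

\begin{proposition}
\label{propfamily}
Let $\g$ be a complex Lie algebra and $d\geq1$. There are a finitely generated commutative $\C$-algebra $R$ and a finitely generated $U(\g)_R$-module $\mc M$ such that, for every $\Omega$, the fibers of $\mc M$ at the $\Omega$-points of $\Spec R$ are, up to isomorphism, exactly the $d$-elementary $\g_\Omega$-modules.
\end{proposition}

\begin{proof}
We let the Lie algebra vary as well. By a \textit{family of rank $n$} we mean a finitely generated commutative $\C$-algebra $R$, a Lie bracket on $R^n$, and a finitely generated module over its enveloping algebra. We claim there is a family whose fibers over any $\Omega$ are, up to isomorphism, exactly the pairs consisting of an $n$-dimensional Lie algebra and a $d$-elementary module. The proposition follows by pulling back to the affine scheme of isomorphisms between $\g$ and the Lie algebra of this family.

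We prove the claim by induction on $n$. Finite disjoint unions of families are families, so we may treat (a)--(d) separately and fix the discrete data in each.

For (a), the discrete data are $\mf s$, $e$ and $\dim V$. Since $\mc W_e$ is finitely generated, its matrix representations of a given size form an affine scheme of finite type. The absolutely simple ones form an open subscheme, which we cover by finitely many affine opens. Over the product of each of these with $\mf z^*$, we apply $Y_e\otimes_{\mc W_e}-$ to the universal representation.

For (b)--(d), fix the dimension $n'<n$ of the smaller Lie algebra, and let $(R',\mf h,\mc N)$ be the family of rank $n'$ given by induction. The parameters are a point $t$ of $\Spec R'$, a Lie bracket on $\Omega^n=\mf h_t\oplus\Omega^{n-n'}$, and the further data below.
\begin{itemize}
\item In (b) there are no further data. We require the projection to $\mf h_t$ to be a homomorphism.
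\item In (c) we add vectors $a_1,\dotsc,a_{n'}\in\mf h_t$ and a linear form $f$ on $\Omega^n$. We require that the bracket extend that of $\mf h_t$, that the $a_i$ span an abelian ideal $\mf a$, that $\mf h_t$ be the stabilizer of $f|_{\mf a}$, and that each $a_i-f(a_i)$ kill $\mc N_t$.
\item In (d) the number $n-n'$ is even, and we add a vector $z\in\mf h_t$. We require that the bracket extend that of $\mf h_t$, that the given decomposition be a Heisenberg decomposition for $z$ and the standard symplectic form, and that $z-1$ kill $\mc N_t$.
\end{itemize}
Apart from the conditions involving $\mc N_t$, these are polynomial equations and rank conditions. When they hold, the vectors killed by all the $a_i-f(a_i)$, or by $z-1$, form a submodule of $\mc N_t$. So the remaining condition need only be tested on finitely many generators of $\mc N$, and it is constructible by generic freeness.

Thus the parameters form a constructible subset of an affine scheme of finite type. Partition it into finitely many integral affine locally closed subschemes over which $\mc N$ becomes free. The required identities hold at every point of such a subscheme, hence over its coordinate ring. Over that ring we form $\mc N$, $\Ind\mc N$ or $\mc F\otimes_\C\mc N$, respectively. These are finitely generated modules whose formation commutes with base change, which proves the claim.
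\end{proof}

We can now prove the main result of this section.

\begin{theorem}
\label{thmrealize}
Let $c(n)$ be as in Corollary \ref{corss}. Let $\g$ be a Lie algebra of dimension at most $n$ over a field $k$, and let $P\subset U(\g)$ be prime of Goldie rank at most $r$. Then for some $\Omega\supset k$ there is a $c(n)r$-elementary $\g_\Omega$-module whose annihilator in $U(\g)$ is $P$.
\end{theorem}

\begin{proof}
We fix $n$ and $r$, write $d=c(n)r$, and induct on $\dim\g$, treating all fields at once. The ideal $\widehat P=\ker(C(P)\otimes_kU(\g)\to Q(P))$ is prime, lies over $P$, and has Goldie quotient ring $Q(P)$. Replacing $k$ and $P$ by $C(P)$ and $\widehat P$, we may assume that the heart of $P$ is $k$. If $P\cap\g\neq0$, we apply the induction hypothesis to $\g/(P\cap\g)$. So assume also that $P\cap\g=0$. Then the center of $\g$ acts by scalars modulo $P$, and has dimension at most one. Write $A=U(\g)/P$ and $Q=Q(P)$.

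\textit{Case 1: $\g$ has a noncentral abelian ideal $\mf a$.} Let $S\subset A$ be the image of $U(\mf a)$. It is a commutative domain by \cite[Proposition 3.3.4]{Dix}. We first show that its nonzero elements are invertible in $Q$. Consider the right ideal
\[\mc T=\{a\in A\mid sa=0\textrm{ for some nonzero }s\in S\}.\]
If $sa=0$ and $x\in\g$, then $s^2xa=xs^2a-2[x,s]sa=0$, so $\mc T$ is an ideal. It is finitely generated as a right ideal, so a single nonzero $s$ kills it. As $A$ is prime, $\mc T=0$. Hence the fraction field $K$ of $S$ lies in $Q$.

Let $f:\mf a_K\to K$ be the $K$-linear extension of $\mf a\to S$, and put $\mf h=(\g_K)^f$. Since $[\g,\mf a]\ne0$ and $P\cap\mf a=0$, we have $\dim_K\mf h<\dim_k\g$. Make $Q$ into a $U(\g_K)$-module by
\[(\gamma\otimes u)\cdot q=uq\gamma,\qquad\gamma\in K,\ u\in U(\g),\ q\in Q.\]
The $f$-eigenspace of $\mf a_K$ in this module is the centralizer $Z$ of $K$ in $Q$. It is stable under $\mf h$ and contains $1$. For $q\in Z$ and $u\in U(\g_K)$ we have $u\cdot q=(u\cdot1)q$. Therefore $u\mapsto u\cdot1$ is a \textit{ring} homomorphism $U(\mf h)\to Q$. Let $B$ be its image, a noetherian subring of $Q$. The natural map $\Ind B\to Q$ is injective by Lemma \ref{lemblattner}, and its image contains $1$. So the annihilator of $\Ind B$ in $U(\g)$ is $P$.

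Let $J_1,\dotsc,J_s$ be the primes of $B$ given by Lemma \ref{lemsubring}, and let $P_i$ be the annihilator in $U(\g)$ of $\Ind(B/J_i)$. This module is a quotient of $\Ind B$, so $P_i\supset P$. On the other hand, the chain
\[B\supset J_s\supset J_{s-1}J_s\supset\dotsb\supset J_1\dotsb J_s=0\]
has successive quotients killed by $J_s,\dotsc,J_1$. By \eqref{eqnindann} and the exactness of induction, $P_1\dotsb P_s$ kills $\Ind B$. Hence $P_i=P$ for some $i$.

The preimage $J\subset U(\mf h)$ of this $J_i$ is a prime of Goldie rank at most $r$, and it contains $a-f(a)$ for all $a\in\mf a_K$. By induction, $J$ is the annihilator in $U(\mf h)$ of a $d$-elementary $\mf h_\Omega$-module $N$, for some $\Omega\supset K$. Then
\[U(\g_\Omega)\otimes_{U(\mf h_\Omega)}N=U(\g_K)\otimes_{U(\mf h)}N\]
is $d$-elementary. By \eqref{eqnindann}, applied over $K$, its annihilator in $U(\g)$ is $P_i=P$.

\textit{Case 2: every abelian ideal is central, and the largest nilpotent ideal $\mf n$ is not abelian.} The center of $\mf n$ is a nonzero abelian ideal of $\g$. So it is the center of $\g$, and it is spanned by an element $z$ with $z-1\in P$. If $\mf n$ had nilpotency class $p\geq3$, then the $(p-1)$st term of its lower central series would be a noncentral abelian ideal. Thus $[\mf n,\mf n]=kz$, and the bracket defines a symplectic form on any complement $\mf v$ to $kz$ in $\mf n$. Put $\mf l=\{x\in\g\mid[x,\mf v]\subset\mf v\}$. By nondegeneracy, for each $x\in\g$ there is a unique $v\in\mf v$ with $x-v\in\mf l$. So $\g=\mf l\oplus\mf v$ is a Heisenberg decomposition.

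The algebra $\mc A(\mf v)$ is simple with center $k$. Hence every ideal of the right hand side of \eqref{eqnheis} is generated by its intersection with the second factor. In particular $A\cong\mc A(\mf v)\otimes U(\mf l)/J$ for a prime ideal $J$ containing $z-1$, and $\rk J\leq r$ by Lemma \ref{lemsubring}. By induction, $J$ is the annihilator in $U(\mf l)$ of a $d$-elementary $\mf l_\Omega$-module $N$. Then $\mc F\otimes N$ is $d$-elementary, and its annihilator in $U(\g)$ is $P$.

\textit{Case 3: $\mf n$ is central.} The radical $\mf r$ of $\g$ satisfies $[\g,\mf r]\subset\mf n$, so it is nilpotent and hence central. Thus $\g$ is reductive. Its center acts by scalars, so Corollary \ref{corss} applied to $[\g,\g]$ finishes the proof.
\end{proof}

\section{Detecting parameters with the heart}
\label{secheart}

From now on $\g$ is a complex Lie algebra and $U=U(\g)$. We call an ideal $I\subset U_K$ \textit{absolutely primitive} if $I_\Omega$ is primitive for some $\Omega\supset K$. The next lemma is a form of Martindale's theory of the central closure; compare \cite{EMO}.

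\begin{lemma}
\label{lemheart}
Let $I\subset U_K$ be absolutely primitive. Put $P=I\cap U$, and view $A=U/P$ as a subring of $B=U_K/I$. For $c\in K$, consider the ideal $J_c=\{a\in A\mid ca\in A\}$ of $A$, and let
\[C=\{c\in K\mid J_c\neq0\}.\]
Then $P$ is prime, $C$ is a subfield of $K$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item There is a $\C$-isomorphism $C\cong C(P)$ which carries $I\cap U_C$ onto $\widehat P$.
\item The ideal $I$ is spanned over $K$ by $I\cap U_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B_\Omega$ is prime and $B=KA$, both $B$ and $A$ are prime. We claim that for $a,b\in A$ with $a\neq0$,
\begin{equation}
\label{eqnprop}
axb=bxa\textrm{ for all }x\in A\quad\Longrightarrow\quad b\in Ka.
\end{equation}
Indeed, the identity then holds for all $x\in B_\Omega$. Let $M$ be a faithful simple $B_\Omega$-module. Its commutant is $\Omega$ by Quillen's lemma, so the density theorem applies over $\Omega$. Choose $v\in M$ with $av\ne0$. If $av$ and $bv$ were independent, some $x$ would satisfy $xav=0$ and $xbv=v$, giving $av=0$. So $bv=\gamma av$ with $\gamma\in\Omega$. Then $(b-\gamma a)xav=0$ for all $x$, so $b=\gamma a$, and necessarily $\gamma\in K$. This proves \eqref{eqnprop}.

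We have $J_cJ_{c'}\subset J_{c+c'}\cap J_{cc'}$, and $cJ_c\subset J_{c^{-1}}$ for $c\ne0$. So $C$ is a field.

(a) For $c\in C$, choose a regular element $s\in J_c$ and put $\iota(c)=(cs)s^{-1}\in Q(P)$. Then
\[a\,\iota(c)=ca\qquad\textrm{for all }a\in J_c.\]
A nonzero ideal of $A$ has zero right annihilator in $Q(P)$. So this formula shows that $\iota(c)$ does not depend on $s$, that it commutes with $A$, and that $\iota:C\to C(P)$ is a homomorphism. Given $\zeta\in C(P)$, choose a nonzero $a\in A$ with $\zeta a\in A$. By \eqref{eqnprop} we have $\zeta a=ca$ for some $c\in K$. Then $c\in C$ and $\iota(c)=\zeta$. So $\iota$ is an isomorphism.

Now let $u=\sum c_i\otimes u_i\in U_C$ and $J=\bigcap_iJ_{c_i}$. For $y\in J$, the element $\sum(c_iy)u_i$ of $A$ is the product of $y$ with the image of $u$ in $B$. It is also the product of $y$ with $\sum\iota(c_i)u_i\in Q(P)$. As $J$ has zero right annihilator in both $B$ and $Q(P)$, one of these images vanishes if and only if the other does.

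(b) We claim that if $c_1,\dotsc,c_s\in K$ are independent over $C$, and $a_j\in A$ satisfy $\sum c_ja_j=0$, then all $a_j$ vanish. Take a counterexample with $s$ minimal, so that $a_1\neq0$. For every $x\in A$ we have
\[\sum_{j\geq2}c_j(a_1xa_j-a_jxa_1)=0.\]
By minimality and \eqref{eqnprop}, $a_j=\gamma_ja_1$ with $\gamma_j\in K$ and $\gamma_1=1$. Then $\gamma_j\in C$ and $\sum\gamma_jc_j=0$, a contradiction.

Write any $u\in I$ as $\sum c_ju_j$, with $u_j\in U_C$ and the $c_j$ independent over $C$. Let $\bar u_j$ be the image of $u_j$ in $B$. There is a nonzero ideal $J$ of $A$ with $J\bar u_j\subset A$ for all $j$. The claim gives $J\bar u_j=0$, and so $u_j\in I$.
\end{proof}

\begin{proposition}
\label{propcharts}
Let $R$ be a finitely generated commutative $\C$-algebra, and let $\mc M$ be a finitely generated $U_R$-module whose fibers over algebraically closed fields are all simple. Then the set
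\[\{\Ann_U(\kappa(t)\otimes_R\mc M)\mid t\in\Spec R\}\]
is contained in the union of the images of finitely many charts.
\end{proposition}

\begin{proof}
By noetherian induction, we may assume $R$ is a domain, and it is enough to treat the points of some nonempty open subset of $\Spec R$. So we may assume there is an ideal $\mc I$ as in Proposition \ref{propann}. Its fibers are absolutely primitive. Let $K$ be the fraction field of $R$, and use the notation of Lemma \ref{lemheart} for the generic fiber $I\subset U_K$.

\textit{Step 1.} We first discard the parameters on which the annihilator does not depend. The subfield $C\subset K$ is finitely generated over $\C$. Choose a finitely generated subalgebra $R_0$ with fraction field $C$, and put $\mc I_0=I\cap U_{R_0}$. Inverting an element of $R_0$, we may assume $\gr(U_{R_0}/\mc I_0)$ is free. By Lemma \ref{lemheart}(b), $\mc I_0$ spans $I$ over $K$. As $\mc I$ and $\mc I_0$ are finitely generated left ideals, after inverting an element of $R$ we have $R_0\subset R$ and $\mc I=R\,\mc I_0$. By Chevalley's theorem, after inverting a further element of $R_0$ in both rings, the map $\Spec R\to T_0=\Spec R_0$ is surjective.

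It follows that every fiber of $\mc I_0$ is absolutely primitive. Moreover, for $t\in T_0$, the prime $P_t=(\mc I_0)_t\cap U$ is the annihilator in $U$ of the fiber of $\mc M$ at any point above $t$. So it suffices to show that some nonempty affine open subset of $T_0$ gives a chart. Condition (i) holds already.

\textit{Step 2.} Since $U_{R_0}/\mc I_0$ is free, the set $\{t\mid u\in P_t\}$ is closed for each $u\in U$. So $t\mapsto P_t$ is continuous. We have
\[A\subset U_{R_0}/\mc I_0\subset B,\]
and specialization at $t$ maps $A$ onto $U/P_t$. Let $c_1,\dotsc,c_s$ generate $R_0$, and put $J=\bigcap_iJ_{c_i}\neq0$. Let $T_1\subset T_0$ be the set of $t$ at which $J$ has nonzero image. It is open and contains the generic point.

Let $\varphi\in R_0$ be a polynomial of degree at most $N$ in the $c_i$, with $N\geq 1$. Then $\varphi J^N$ is an ideal of $A$. For $t\in T_1$, the image of $J^N$ in the prime ring $U/P_t$ is nonzero, and therefore
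\[\varphi(t)=0\quad\Longleftrightarrow\quad\varphi J^N\subset P_t/P.\]
So every closed subset of $T_1$ is the preimage of a closed subset of $\Spec U$. Distinct points of $T_1$ have distinct closures, so $t\mapsto P_t$ is injective on $T_1$ and is a homeomorphism onto its image. This is condition (iii).

Finally, let $t\in T_1$. Specializing the inclusion $c_iJ\subset A$ shows that $c_i(t)$ lies in the subfield of $\kappa(t)$ which Lemma \ref{lemheart} attaches to $(\mc I_0)_t$. That subfield is therefore all of $\kappa(t)$, and part (a) of the lemma gives condition (ii). So any nonempty affine open subset of $T_1$ gives a chart.
\end{proof}

\section{The partition of the prime spectrum}
\label{secpart}

We now assemble the results above.

\begin{theorem}
\label{thmmain}
There are countably many charts $(T_i,\mc I_i)$, with $T_i$ smooth, such that:
\begin{enumerate}[label=(\alph*)]
\item $\Spec U$ is the disjoint union of their images, and $\Prim U$ is the disjoint union of the images of their sets of closed points;
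\item a subset of $\Spec U$ meets only finitely many of these images if and only if the Goldie rank is bounded on it.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $r\geq1$. By Theorem \ref{thmrealize} and Propositions \ref{propfamily} and \ref{propcharts}, finitely many charts cover the primes of Goldie rank at most $r$. Listing these for $r=1,2,\dotsc$ in turn, we get a sequence of charts which covers $\Spec U$, and in which the primes of bounded Goldie rank are covered by an initial segment.

We next make the images disjoint. Let $(T,\mc I)$ and $(T',\mc I')$ be charts, and let $Z\subset T\times T'$ be the set of points at which the two ideals have the same fiber. It is closed, because both ideals are finitely generated and both quotients are projective. If a point of $Z$ lies over $t$ and $t'$, then $P_t=P_{t'}$. Conversely, if $P_t=P_{t'}=P$, then the isomorphisms $\kappa(t)\cong C(P)\cong\kappa(t')$ of condition (ii) give a point of $Z$ over $t$ and $t'$. So the set of $t'$ for which $P_{t'}$ lies in the image of $T$ is the projection of $Z$, and it is constructible.

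Remove from each chart of our sequence the points whose primes occur in an earlier chart. What remains is constructible, so it is a finite disjoint union of smooth integral affine locally closed subschemes. The restriction of a chart to such a subscheme is again a chart. These charts satisfy (a), since by the Dixmier--Moeglin equivalence $P_t$ is primitive if and only if $\kappa(t)=\C$. By construction, a set of bounded Goldie rank meets only finitely many of their images.

It remains to see that the Goldie rank is bounded on the image of a chart. By condition (ii), $Q(P_t)$ is also the Goldie quotient ring of $U_{\kappa(t)}/\mc I_t$. So Lemma \ref{lemmult} gives $\rk P_t\leq m(U_{\kappa(t)}/\mc I_t)$, and by condition (i) the right hand side does not depend on $t$.
\end{proof}

\begin{corollary}
\label{corbounded}
For each $r$, the primitive ideals $I\subset U$ of Goldie rank at most $r$ are generated as left ideals in bounded degree, and the algebras $U/I$ have only finitely many Hilbert functions.
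\end{corollary}

\begin{proof}
These ideals are fibers at closed points of finitely many charts $(T,\mc I)$. Each $\mc I$ is a finitely generated left ideal, and its fibers share one Hilbert function by condition (i).
\end{proof}

The theorem also shows that near a given prime, all primes of bounded Goldie rank are its specializations within one chart.

\begin{corollary}
\label{corros}
Let $P\in\Spec U$ be the image of the point $\eta\in T_i$, and let $r\geq1$. There is an ideal $J\supsetneq P$ such that every prime of Goldie rank at most $r$ which contains $P$ but not $J$ is $P_t$ for a unique $t$ in the closure of $\eta$ in $T_i$.
\end{corollary}

\begin{proof}
In each of the finitely many charts which meet the primes of Goldie rank at most $r$, consider the closed set $\{t\mid P_t\supset P\}$. Let $J$ be the intersection of the ideals $P_\xi$, where $\xi$ runs over the generic points of these sets other than $\eta$; put $J=U$ if there are none. Each $P_\xi$ strictly contains the prime $P$, so $J$ does too. If $t$ is in the closure of such a $\xi$, then $P_t\supset P_\xi\supset J$ by continuity. The corollary follows.
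\end{proof}

\section{Remarks on the orbit method and some examples}
\label{secrem}

By Rosenlicht's theorem, the space of orbits of the algebraic adjoint group on $\g^*$ is a finite disjoint union of varieties. The orbit method compares these orbits with the completely prime primitive ideals, that is, those of Goldie rank one. Theorem \ref{thmmain} gives a corresponding finiteness statement for these ideals, for every $\g$, without constructing a map between ideals and orbits. Likewise Corollary \ref{corros} is a counterpart of the fact that rational invariants separate general orbits. When $\g$ is solvable every prime is completely prime, so our partition of $\Spec U$ is finite.

The example $\g=\mf{sl}_2$ shows the limits of these statements. One chart is the affine line of values of the Casimir element, whose generic point gives the zero ideal. The others are points, one for each finite dimensional simple module. Every nonempty open subset of $\Prim U$ is cofinite, so it contains two distinct ideals, one inside the other. Hence Corollary \ref{corros} fails for $P=0$ without the bound on Goldie rank. It also follows that no infinite locally closed subset of $\Prim U$ is homeomorphic to a variety, so the parts in Theorem \ref{thmmain} cannot be required to be locally closed.

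The constant in Theorem \ref{thmrealize} depends only on $\dim\g$, but the degree bound in Corollary \ref{corbounded} must depend on $\g$ itself. Indeed, let $p$ be a positive integer, and let $\g$ have basis $h,x,y$ with $[h,x]=x$, $[h,y]=py$ and $[x,y]=0$. The normal element $y-x^p$ generates a completely prime primitive ideal, and this ideal has no nonzero element of degree less than $p$.

Finally, we have shown that the Goldie rank is bounded on each part. We do not claim that it is constant there, and we do not describe the inclusions between ideals in different parts.

\end{document}
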